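\documentclass[a4paper,12pt]{article}
\usepackage{a4wide,amsmath,amssymb,theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\m{{\mathfrak m}}
\def\a{{\mathfrak a}}
\def\P{{\cal P}}
\def\Q{{\cal Q}}
\def\O{{\cal O}}
\def\B{{\cal B}}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ind}{ind}
\newcommand{\proof}{\noindent{\bf Proof:}\par}

\begin{document}
\title{Integral open Gromov-Witten invariants in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:}

Let $L$ be a closed connected oriented Lagrangian submanifold of a closed symplectic six-manifold $X$. We define open Gromov-Witten invariants of $(X,L)$ over the integers, with no assumption on Maslov zero discs and none on the kernel $\Gamma$ of $H_1(L;\Z)\to H_1(X;\Z)$. They take values in a deformation of the group ring of $\Gamma$. When $\Gamma$ is finite of exponent $\nu$, they yield numbers in $\Z[1/\nu]$, hence integers when $\Gamma=0$. In the absence of Maslov zero discs they specialize to Welschinger's counts weighted by linking numbers. The main step is to show that the correction due to the multiple covers of Maslov zero discs has integer coefficients.

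\medskip
\noindent{\small Keywords: holomorphic discs, Gromov-Witten invariants. AMS Classification: 53D45.}

\section*{Introduction}

The number of pseudo-holomorphic discs with boundary on a Lagrangian submanifold $L\subset X$ and subject to incidence conditions depends on the almost-complex structure, because discs break in one-parameter families. In dimension six, Welschinger \cite{Wel} compensated for this by adding disconnected discs, weighted by linking numbers of their boundaries. He obtained invariants in a commutative ring $A$ under three hypotheses: $L$ bounds no Maslov zero pseudo-holomorphic disc, $H_1(L;A)$ injects into $H_1(X;A)$, and at least one incidence condition lies in $L$.

Maslov zero discs come with multiple covers, and the theories that allow them have so far required a field of characteristic zero. Fukaya \cite{Fuk11} and Iacovino \cite{Iac} treated Calabi-Yau threefolds. Solomon and Tukachinsky \cite{ST} defined real invariants by means of bounding cochains, under regularity assumptions, and Chen \cite{Chen} identified a geometric version of them with Welschinger's. Haney \cite{Han} gave a construction over any field of characteristic zero. Hirschi and Hugtenburg \cite{HH} removed the regularity assumptions. Their invariants are real numbers, expected to be rational, and require $L$ to be weakly unobstructed. Shende and Zhang \cite{SZ} refined Welschinger's count to a skein-valued one which allows Maslov zero discs, with rational coefficients. Fukaya algebras over $\Z$ are constructed in \cite{FOOOZ}, \cite{Rab}, but we know of no such disc counts derived from them.

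In this paper we remove the first two hypotheses while keeping integer coefficients. Let $\Gamma$ be the kernel of $H_1(L;\Z)\to H_1(X;\Z)$. To a generic almost-complex structure we associate a ring $\Q$, which is a deformation of the group ring of $\Gamma$ over an integral Novikov ring. Each disc $u$ satisfying the incidence conditions has a weight $\chi(\partial u)\in\Q$. We prove that the ring $\Q$ and the weighted number of discs $\Phi\in\Q$ are independent of all choices, up to isomorphisms that are the identity in area zero, see Theorem \ref{theomain}. The third hypothesis can be dropped as well when $L$ bounds a four-chain, by adding the usual correction by spheres \cite{Fuk11}. If $\Gamma$ is finite of exponent $\nu$, then $\Phi$ yields numerical invariants in $\Z[1/\nu]$, see Corollary \ref{cornumbers}. In particular, every Lagrangian integral homology sphere has integer invariants. For torsion-free rings $A$, this removes the hypothesis on Maslov zero discs from Welschinger's result without adding another one. For every ring $A$, his numbers are images of $\Phi$, see Proposition \ref{propcompare}.

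The weight $\chi(\partial u)$ is the holonomy along $\partial u$ of a solution of the Maurer-Cartan equation of Fukaya, Oh, Ohta and Ono, solved on the complement of a graph of $L$. It is a priori a power series with real coefficients. We show that it is a Laurent polynomial with integer coefficients by creating an auxiliary simple disc and moving it across a given Maslov zero disc, see Proposition \ref{propint}. The idea of reading a wall-crossing factor off the counts of other discs comes from Auroux \cite{Aur}. That Maurer-Cartan spaces and potentials are invariant up to changes of coordinates is known in characteristic zero, see \cite{Fuk10}, \cite{Yuan}. Our isolating neighbourhoods are the clusters of Ionel and Parker \cite{IP}, and the exchange of a point of $L$ for a small linking sphere is taken from \cite{ST2}, \cite{Chen}.

Our results have three limits. The incidence conditions are points of $L$ and points or surfaces of $X\setminus L$, and we do not treat the other cycles allowed in \cite{Wel}. When $\Gamma$ is infinite, or when $\nu$ is not invertible in $A$, we obtain the ring-valued invariant but do not extract numbers in $A$ from it if Maslov zero discs are present. Finally, we do not compare our numbers with those of \cite{HH}, \cite{SZ} when such discs are present.

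The first section collects what we need about moduli spaces of discs. The second one defines the holonomies and proves their integrality. The third one contains the statement and the proof of the main theorem.

\section{Pseudo-holomorphic discs subject to constraints}

Throughout, $(X,\omega)$ is a closed connected symplectic six-manifold and $L$ is a closed connected oriented Lagrangian submanifold equipped with a Spin structure. The Maslov index $\mu_L$ is even. Homology has integer coefficients unless otherwise stated. We fix an area bound $E>0$.

\subsection{Rigid curves}

\subsubsection{General position}

A {\it constraint} is a point or a closed oriented surface of $X\setminus L$. A {\it datum} consists of a smooth $\omega$-tame almost-complex structure $J$ and of disjoint constraints $B_0,\dots,B_s$. A {\it family} is a path $(J_\tau)_{\tau\in[0,1]}$ together with disjoint oriented bordisms of the constraints, embedded in $[0,1]\times(X\setminus L)$, on which $\tau$ is a Morse function. Oriented bordism agrees with homology in dimension two, so two data with homologous constraints are the ends of a family.

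A {\it curve of class} $\alpha=(d,I)$ is a stable disc with boundary on $L$, or a stable sphere, of degree $d\in H_2(X,L)$, which carries for each $j\in I$ an interior marked point mapped to $B_j$. We disregard boundary marked points unless we mention them, so a constant disc with a sphere attached counts as a disc. The expected dimension is the even integer
$$\ind(\alpha)=\mu_L(d)-\sum_{j\in I}(4-\dim B_j).$$
A curve is {\it rigid} if it is non-constant and of index zero. It is {\it simple} if its domain is smooth and its injective points are dense. A regular rigid simple curve $u$ has a sign $\sgn(u)$, for which we follow the conventions of \cite{Wel}.

\begin{lemma}\label{lemmareg}
Let $u$ be an immersed rigid simple curve and $O$ an open set meeting its image. Then $u$ can be made regular by a small perturbation of $J$ in $O$ which keeps it holomorphic. In the universal moduli space of such curves, the non-regular ones lie in a countable union of hypersurfaces.
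\end{lemma}

\proof
The argument is the usual one, compare \cite{IP}. Suppose that the normal linearized operator, with its incidence conditions, has kernel and cokernel of dimension $k>0$. Pick non-zero elements $\xi$ and $\xi^*$ in them. By unique continuation, both are non-zero at some interior injective point mapped to $O$. Changing the normal derivative of $J$ along $u$ adds to the operator an arbitrary term $Z$ of order zero supported near this point. Choose $Z$ with $\langle Z\xi,\xi^*\rangle\neq0$. The locus where the kernel has dimension $k$ is locally the zero set of a $k\times k$ matrix, one entry of which has non-zero derivative in the direction $Z$. This proves the second claim. It also shows that the kernel can be made smaller, and the first claim follows by induction. $\square$\\

An {\it accident} is an interior point of a rigid simple curve mapped to $L$, or a pair of boundary points of rigid simple discs with the same image.

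\begin{prop}\label{propgeneric}
A generic family has the following properties.
\begin{enumerate}
\item No curve has negative index. The image of a rigid curve is a union of rigid simple curves carrying disjoint sets of constraints, and those which carry a constraint have multiplicity one.
\item At each time there are countably many rigid simple curves and at most one accident, which occurs transversally. Apart from accidents and common point constraints, these curves are embedded and disjoint.
\item At a dense set of times there is no accident and the rigid simple curves are regular. We call these times and their data generic.
\end{enumerate}
The same holds for generic paths of structures that agree with a given generic $J$ on a closed set $\overline V$. In that case, given a countable union of curves of $L$, we may also count as an accident a point where it meets the boundary of a rigid simple disc not contained in $\overline V$.
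\end{prop}

\proof
We use the standard transversality theorem \cite{McDSal}: conditions on the values and derivatives of simple curves have the expected codimension, provided each curve has an injective point, lying on none of the others, near which $J$ may vary. An interior point on $L$ has codimension one, as does a coincidence of two boundary points. Any other coincidence, a critical point, or passage through a critical point of a bordism has codimension at least two.

In particular a simple curve has finitely many double points and finitely many interior points on $L$. By unique continuation, two simple curves sharing an open piece then coincide, compare \cite{Laz}. So the theorem applies to any collection of distinct simple curves. In the relative case, the curves contained in $\overline V$ are $J$-holomorphic, and the others have injective points outside $\overline V$.

A simple curve with any set of constraints has even index at least $-1$, hence non-negative index. By the theorem of Kwon-Oh and Lazzarini \cite{KO}, \cite{Laz}, the image of any curve is a finite union of simple curves $u_a$, and its degree is $\sum k_a[u_a]$ with $k_a\geq1$. Assign each constraint to one of the $u_a$ which meets it. Then
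$$\ind(\alpha)=\sum_a\big(\ind(u_a)+(k_a-1)\mu_L(u_a)\big),$$
and all the terms are non-negative. This gives the first property.

The rigid simple curves of the family form a one-manifold. By Lemma \ref{lemmareg} and the Sard-Smale theorem, countably many of them are non-regular. The others are isolated at their time, which gives countability. The remaining claims follow from the list of codimensions. $\square$\\

For a generic datum, a rigid disc is therefore a possibly nodal cover of a single embedded disc. If it carries a constraint, it is this embedded disc itself, and by Gromov compactness there are finitely many such discs of area at most $E$. There may be infinitely many simple Maslov zero discs of area at most $E$.

\begin{lemma}\label{lemmaisol}
Let $\tau_0$ be a time of a generic family, $Y\subset X$ be compact and $E'>0$. For all but countably many $\delta>0$, the $\delta$-neighbourhood $\O$ of $Y$ is {\em isolating}: over a neighbourhood of $\tau_0$, the rigid discs of area at most $E'$ with image in $\O$ form an open and closed subset of the space of such discs.
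\end{lemma}

\proof
The greatest distance from a point of a disc to $Y$ is continuous in the Gromov topology and takes countably many values at time $\tau_0$. Choose $\delta$ outside these values and use compactness. $\square$

\subsubsection{Points of the Lagrangian}

A {\it linking sphere} of $p\in L$ is a small sphere in the normal fibre of $L$ at $p$. Its class in $H_2(X\setminus L)$ does not depend on $p$.

\begin{lemma}\label{lemmapoints}
Suppose that some of the $B_j$ are linking spheres of points $p_j$, and that $J$ is generic with respect to these points and to the other constraints. For small radii and a suitable orientation, the following holds in area at most $E$. No rigid sphere carries one of these $B_j$. The rigid discs carrying them are in sign-preserving bijection with, and close to, the discs obtained by requiring instead that the boundary pass through $p_j$.
\end{lemma}

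\proof
Passing through $p_j$ has codimension two at a boundary point and four at an interior point, while meeting $B_j$ has codimension two. By the dimension count above, when the radii go to zero our curves converge to regular embedded discs whose boundaries pass through the relevant $p_j$. Near $p_j=0$, choose coordinates in which $L=\R^3\subset\C^3$ and $J$ is standard along $L$. By regularity, the nearby discs satisfying the other conditions are, to first order, $\zeta\mapsto a+\zeta v$, $\Im\zeta\geq0$, with parameter $a\in v^\perp\subset\R^3$. Exactly one of them meets a small sphere of $i\R^3$, transversally and with a universal sign. $\square$\\

From now on, points of $L$ are replaced by their linking spheres. These spheres bound in $X$, which shows why interior constraints have to be taken up to homology in $X\setminus L$, as in \cite{Chen}.

\subsection{Operations on differential forms}

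Let $\P$ be a point or the interval $[0,1]$, equipped with a datum or a family. Let ${\cal M}_{k+1}(\alpha)$ be the space of discs of class $\alpha$ with cyclically ordered boundary marked points $z_0,\dots,z_k$, and $ev_i:{\cal M}_{k+1}(\alpha)\to\P\times L$ the evaluation maps. We use the following result of Fukaya, Oh, Ohta and Ono. It combines Theorems 2.16 and 2.21 of \cite{FOOOII} with Theorem 21.35 of \cite{FOOOK}, as constructed in Chapter 22 of that book.

\begin{theo}\label{theoFOOO}
Given finitely many pairs $(k,\alpha)$, the spaces ${\cal M}_{k+1}(\alpha)$ carry oriented Kuranishi structures and CF-perturbations, depending on a small parameter, with the following properties.
\begin{enumerate}
\item The map $ev_0$ is a submersion on the perturbed spaces, so that
$$\m_{k,\alpha}(h_1,\dots,h_k)=\pm(ev_0)_!(ev_1^*h_1\wedge\dots\wedge ev_k^*h_k)$$
is an operation of degree $2-k-\ind(\alpha)$ on $\Omega^*(\P\times L)$. The spaces of constant discs are not perturbed. For $\alpha=0$ the only non-zero operations are $\m_1=\pm d$ and $\m_2=\pm\wedge$, with the usual signs.
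\item Apart from those over $\partial\P$, the faces of ${\cal M}_{k+1}(\alpha)$ are the fibre products of two such spaces over $\P\times L$, with the product perturbations. Stokes' formula and the composition formula thus give the $A_\infty$ relations
$$\sum(-1)^{\sum_{j<i}(\deg h_j-1)}\m_{k_1,\alpha_1}\big(h_1,\dots,h_{i-1},\m_{k_2,\alpha_2}(h_i,\dots),\dots,h_k\big)=0,$$
the sum being over $i$, $k_1+k_2=k+1$ and $\alpha_1+\alpha_2=\alpha$.
\item The perturbed spaces converge to the moduli spaces when the parameter goes to zero.
\item Choices made at the two ends of a family, for small values of the parameter, extend to the family. $\square$
\end{enumerate}
\end{theo}

The constraints enter as follows. We write each of them, or its bordism, as the zero set of the tautological section of its normal bundle over a tubular neighbourhood. We then add the pull-back of this bundle to the obstruction bundles of the spaces with interior marked points of \cite{FOOOII}. To obtain a tree-like K-system in the sense of \cite{FOOOK}, whose classes form a group, we allow a constraint to be repeated, divide by the permutations of the corresponding marked points and count one unit of energy per constraint. The classes with repetitions will always have weight zero.

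We call such a choice a {\it model}. A model is always taken small enough for the finitely many sets and cycles under consideration.

Let $S$ be a commutative $\R$-algebra with a nilpotent ideal $\a$.

\begin{defi}
A {\em weight} is a locally constant function $w$ on the space of discs over $\P$, independent of the boundary marked points, such that $w(u)=w(u_1)w(u_2)$ whenever $u$ is the union of $u_1$ and $u_2$ at a boundary node. It equals $1$ on constant discs. On the other discs it takes values in $\a$, and it vanishes except on rigid discs of bounded area. We denote by $K(w)\subset\P\times L$ the compact union of the boundaries of the non-constant discs of non-zero weight.
\end{defi}

By the third property, the integrals of Theorem \ref{theoFOOO} split along the level sets of $w$. Inserting $w$ in them and summing over $\alpha\neq0$ gives operations $\m_k^w$. As $w$ is multiplicative, the second property shows that these operations, added to $\m_1$ and $\m_2$, satisfy the $A_\infty$ relations. The forms $\m_k^w(h_1,\dots,h_k)$ are supported in an arbitrarily small neighbourhood of $K(w)$ and depend only on the $h_i$ in this neighbourhood. So $\m^w_k$ acts on $\Omega^*(\P\times U)\otimes S$ for every open set $U\subset L$ such that $K(w)\subset\P\times U$.

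Let $\Lambda$ be the ring spanned over $\Z$ by the monomials $T^\alpha=T^d\prod_{j\in I}t_j$, where $I\subset\{1,\dots,s\}$ and either $d=0$ or $\omega(d)>0$. We impose $t_j^2=0$, and $T^d=0$ if $\omega(d)>E$. Let $\Lambda_+$ be the ideal spanned by the monomials with $d\neq0$. Its elements are nilpotent.

The {\it standard weight} gives the value $T^\alpha$ to the rigid discs of class $\alpha$ which do not carry $B_0$, and zero to the other non-constant discs. In a generic family it is multiplicative, since no curve has negative index. We denote its set $K(w)$ by $K$. For a generic datum, $K$ is a compact countable union of disjoint circles.

\section{Holonomies and their integrality}

\subsection{The Maurer-Cartan equation}

Let $w$ be a weight and $K(w)\subset\P\times U$. For $b\in\Omega^1(\P\times U)\otimes\a$, define two-forms
$$F(b)=\sum_{k\geq0}\m_k^w(b,\dots,b),\qquad R(b)=\m_1b+F(b).$$
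We call $b$ a {\it solution} if $R(b)=0$. Since the wedge product is graded commutative, the terms containing $\m_2$ cancel in the $A_\infty$ relations, which give
\begin{equation}\label{bianchi}
\m_1R(b)+\sum\m_k^w(b,\dots,b,R(b),b,\dots,b)=0.
\end{equation}
A solution is closed away from $K(w)$. We set $\hol_c(b)=\exp(\eta\int_cb)$ for a one-cycle $c$, where $\eta=\pm1$ is a universal sign fixed in Lemma \ref{lemmadisc}.

We call $U$ {\it thin} if it has the homotopy type of a finite graph. {\it Coordinate loops} are then loops $c_1,\dots,c_g$ which form a basis of $H_1(U)$ and avoid $K(w)$ at all times. The {\it coordinates} of a solution are its holonomies along them.

\begin{lemma}\label{lemmasol}
\begin{enumerate}
\item If $\P$ is a point and $U$ is thin, every $y\in(1+\a)^g$ is the tuple of coordinates of a solution.
\item If $\P=[0,1]$, every solution at $\tau=0$ extends to $\P\times U$.
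\item If $\P=[0,1]$ and $U$ is thin, two solutions at $\tau=0$ and $\tau=1$ with the same coordinates have a common extension to $\P\times U$.
\end{enumerate}
In the last two cases, the holonomy along a cycle avoiding $K(w)$ at all times is independent of $\tau$.
\end{lemma}

\proof
Start from any form $b$ with the prescribed periods or boundary values. Suppose that $R(b)$ has coefficients in $\a^n$. By (\ref{bianchi}) it is closed modulo $\a^{n+1}$, and it vanishes where $b$ is prescribed. Changing $b$ by a form $\beta$ with coefficients in $\a^n$ changes $R(b)$ by $\m_1\beta$ modulo $\a^{n+1}$. The obstruction to the next step therefore lies in $H^2(U)$, in $H^2(\P\times U,\{0\}\times U)$ or in $H^2(\P\times U,\partial\P\times U)$ respectively.

The first two groups vanish. In the first case we restore the periods by adding a closed form with coefficients in $\a^n$. The third group is $H^1(U)$ and is detected by integration over the $\P\times c_i$. There $R(b)=\pm db$, so these integrals vanish by Stokes' formula. The last claim also follows from Stokes' formula. $\square$\\

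Fix a generic datum, the standard weight, a thin open set $U\supset K$ and coordinate loops. Apply the third statement to the constant family. It shows that the holonomy of a solution along a cycle $c$ of $U\setminus K$ depends only on the coordinates of the solution, and not on the small model. Take $S=(\Lambda\otimes\R)[x_1,\dots,x_g]/(x)^n$, with $\a$ generated by the $x_i$ and finitely many monomials of $\Lambda_+$, and take $y_i=e^{x_i}$. Letting $n$ grow, we obtain a homomorphism
$$\chi:H_1(U\setminus K)\longrightarrow(\Lambda\otimes\R)[[x_1,\dots,x_g]]^\times .$$
The holonomies of a solution with any other coordinates are obtained by substitution. We embed the group ring $\Lambda[H_1(U)]$ in this ring of power series by $[c_i]\mapsto y_i$, and write $y^\lambda$ for the image of $\lambda\in H_1(U)$.

\subsection{Contribution of regular discs}

An embedded regular rigid disc $u$ is isolated. The ways of marking it form an open and closed subset of ${\cal M}_{k+1}(\alpha)$, and we denote the contribution of this subset by $\m_{k,u}$. The next lemma is the divisor formula of \cite{Fuk10} for such a disc. We prove it because our models are not assumed compatible with forgetful maps.

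\begin{lemma}\label{lemmadisc}
There is a universal choice of $\eta$ with the following property. Let $b$ be a closed one-form near $\partial u$ with coefficients in $\a$, and $F_u(b)=\sum_k\m_{k,u}(b,\dots,b)$. For every two-chain $\Sigma$ whose boundary avoids $\partial u$,
$$\int_\Sigma F_u(b)=\pm\sgn(u)\,(\Sigma\cdot\partial u)\,\hol_{\partial u}(b),$$
where the sign is universal.
\end{lemma}

\proof
Choose a tubular neighbourhood of $\partial u$, with projection $\theta$ onto $\partial u\cong\R/\Z$. The faces of the space of markings of $u$ involve only constant bubbles. The $A_\infty$ relations thus show that $F_u(b)$ is closed. They also show that its derivative in the direction of an exact form $dh$ is $\pm d\sum\m_{k,u}(b,\dots,h,\dots,b)$. All these forms have compact support in the neighbourhood. We may therefore assume that $b=x\,d\theta$ and $\Sigma=\theta^{-1}(0)$.

Let $Z_k$ be the perturbed space of markings of $u$ such that $ev_0\in\Sigma$, and let $\Theta=(\theta\circ ev_i)_{1\leq i\leq k}:Z_k\to(\R/\Z)^k$. Up to sign, $\int_\Sigma\m_{k,u}(d\theta,\dots,d\theta)$ is the integral over $Z_k$ of the pull-back of the volume form. Constant discs are not perturbed, so $\Theta$ maps the boundary of $Z_k$ into the hyperplanes $\theta_i=\theta_{i+1}$, where $0\leq i\leq k$ and $\theta_0=\theta_{k+1}=0$. By Stokes' formula, $\Theta$ has a degree over each chamber of their complement, and by the change of variables formula the integral is the sum of the degrees times the volumes. The unperturbed space is regular, so it computes these degrees. Its interior is mapped diffeomorphically onto the chamber $0<\theta_1<\dots<\theta_k<1$. Hence $\int_\Sigma\m_{k,u}(d\theta,\dots,d\theta)=\epsilon_k/k!$ with $\epsilon_k=\pm1$, and $\epsilon_0$ is $\sgn(u)$ up to a universal sign.

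The ratio $\epsilon_k/\epsilon_{k-1}$ is determined by comparing the orientation of $Z_k$ with that of its face $z_1=z_0$. This comparison is recorded by the relative sign of $\m_{k,u}(\m_1h,b,\dots,b)$ and $\m_2(h,\m_{k-1,u}(b,\dots,b))$ in the $A_\infty$ relation, where $h$ is a function. That sign depends neither on $k$ nor on $u$. So $\epsilon_k=\eta^k\epsilon_0$ with $\eta$ universal, and we sum over $k$. $\square$\\

Suppose that the datum is generic and that $u$, of class $\alpha$ and area at most $E$, carries some $B_j$ but not $B_0$. Near $\partial u$ the equation reads $\m_1b+T^\alpha F_u(b)=0$. Setting $t_j=0$ in $b$ makes it closed there and does not change $T^\alpha F_u(b)$. Let $m_u$ be a small positive meridian of $\partial u$ and $\partial u^+$ a parallel copy of $\partial u$. Since $(T^\alpha)^2=0$, Stokes' formula and Lemma \ref{lemmadisc} give
\begin{equation}\label{meridian}
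\chi(m_u)=1+\kappa\,\sgn(u)\,T^\alpha\chi(\partial u^+),
\end{equation}
where $\kappa$ is a universal sign. We shall see in \S\ref{subsubcompare} that $\kappa=1$.

\begin{lemma}\label{lemmaflux}
Let $w=w_0+t_0w_1$ be a weight over $[0,1]$ with values in $S[t_0]/(t_0^2)$, each value lying in $S$ or in $t_0S$. Assume that $K(w)\subset[0,1]\times U$, and let $b$ be a solution for $w_0$ on $[0,1]\times U$. Let $\Sigma\subset U$ be a two-disc such that, at all times, $\Sigma$ avoids $K(w_0)$, $\partial\Sigma$ avoids $K(w)$, and $\Sigma\cdot\partial u=1$ whenever $w_1(u)\neq0$. Assume that at both ends the discs with $w_1(u)\neq0$ are embedded and regular, with boundaries disjoint from $K(w_0)$. Then
$$\sum_u\sgn(u)\,w_1(u)\,\hol_{\partial u}(b)$$
takes the same value at both ends.
\end{lemma}

\proof
For the weight $w$ we have $R(b)=t_0F_1(b)$, where $F_1$ is defined like $F$ with $w_1$ in place of $w$. By (\ref{bianchi}) and $t_0^2=0$, the form $F_1(b)$ is closed away from $K(w_0)$. It vanishes near $[0,1]\times\partial\Sigma$. So its integral over $\Sigma$ is the same at both ends, where Lemma \ref{lemmadisc} computes it. $\square$

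\subsection{Integrality}

\begin{prop}\label{propint}
For a generic datum and every cycle $c$ of $U\setminus K$, the series $\chi(c)$ belongs to $\Lambda[H_1(U)]$. More precisely,
$$\chi(c)=y^{[c]}\Big(1+\sum\pm T^\alpha y^\lambda\Big),$$
a finite sum in which $\alpha=(d,I)$ has $d\neq0$ and $\lambda\in H_1(U)$ is mapped to $\partial d\in H_1(L)$.
\end{prop}

The proof occupies the rest of this subsection.

\subsubsection{Reduction to a meridian}

Let $\B$ be the set of finite sums of terms $\pm T^\alpha\chi(c)$, where $\alpha=(d,I)$, the class $d$ is a non-empty sum of degrees of non-constant $J$-holomorphic discs, and $c$ is homologous to $\partial d$ in $L$. The set $\B$ is stable under products and its elements are nilpotent, so $1+\B$ is a group. We claim that
\begin{equation}\label{claim}
\chi(m)\in1+\B\quad\text{for every cycle $m$ of $U\setminus K$ which bounds in $U$.}
\end{equation}
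This implies the proposition. Indeed, any cycle $c$ is the sum of such an $m$ and of a combination of coordinate loops, so $\chi(c)\in y^{[c]}(1+\B)$. We substitute this formula into itself. The process stops because the areas of non-constant discs are bounded away from zero.

Call a point of $U$ {\it good} if it has a neighbourhood $\Omega$ such that $\chi$ maps all the cycles of $\Omega\setminus K$ into $1+\B$. Points outside $K$ are good. If a cycle of $U\setminus K$ bounds in an open set of good points, then its image under $\chi$ lies in $1+\B$. To see this, subdivide a bounding chain into small simplices and move their edges off $K$, which is a countable union of curves. So it suffices to show that every point is good.

Suppose that the closed set of bad points is not empty. It lies in a countable union of circles. By Baire's theorem there are a rigid simple disc $D$ and a ball $\Omega\subset U$ such that $\Omega\cap\partial D$ is an unknotted arc, and the bad points of $\Omega$ form a non-empty subset of this arc. It is enough to find one cycle $m$ of $\Omega\setminus K$ which links the arc once and satisfies $\chi(m)\in1+\B$. Every cycle of $\Omega\setminus K$ then differs from a multiple of $m$ by a boundary in $\Omega\setminus\partial D$, so all points of $\Omega$ are good, a contradiction.

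If $D$ carries a constraint, (\ref{meridian}) provides $m$. We now assume that it carries none, so that $\mu_L(D)=0$ and $D$ avoids the constraints.

\subsubsection{An auxiliary disc}

Pick $q\in\Omega\cap\partial D$ and a line of $T_qL$ close to, but distinct from, the tangent line of $\partial D$. There is a small embedded $J$-holomorphic half-disc with boundary on $L$ tangent to this line at $q$, as one sees by rescaling and applying the implicit function theorem. We can thus find a $C^1$-small perturbation $P$ of $D$, with boundary in $U$, which agrees with this half-disc near $q$. By general position we arrange that $P\cap D=\{q\}$. The disc $P$ is embedded, has Maslov index zero, avoids the constraints and meets $L$ only along its boundary.

The tangent planes of $P$ are nearly $J$-invariant. So there are a neighbourhood $V$ of $D$, with $P\not\subset\overline V$, and a tame structure equal to $J$ on $\overline V$ for which $P$ is holomorphic. Let ${\cal J}_V$ be the connected space of tame structures equal to $J$ on $\overline V$. By Lemma \ref{lemmareg} we may assume that $P$ is regular. It then deforms with the structure in ${\cal J}_V$, and the universal evaluation map at a boundary point is a submersion onto $L$.

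Hence there is a short generic path $J_\tau$ in ${\cal J}_V$, with a family of regular discs $P_\tau$ close to $P$, such that $\partial P_\tau$ crosses $\partial D$ transversally at a time $\tau_0$ and a point $q_0\in\Omega$. Moreover $P_{\tau_0}\cap D=\{q_0\}$. We apply the relative version of Proposition \ref{propgeneric} with the set $K$. It shows that
\begin{quote}
$(*)$ \ $q_0$ is the only point where $K$ meets the boundary of a rigid simple $J_{\tau_0}$-holomorphic disc not contained in $\overline V$.
\end{quote}

\subsubsection{A local weight}

Let $\Sigma\subset U\setminus K$ be a small two-disc meeting $\partial P_{\tau_0}$ once, positively. Let $E'=E+\omega(P)$ and let $\O$ be a small isolating neighbourhood of $D\cup P_{\tau_0}$, given by Lemma \ref{lemmaisol}. We require that $\O$ avoid $\partial\Sigma$ and that $\overline\O\cap L\subset U$.

For $\tau$ near $\tau_0$, Gromov compactness shows that a disc $u$ of area at most $E'$ in $\O$ is close to a stable map into $D\cup P_{\tau_0}$. The non-constant components of such a map are branched covers of $D$ or of $P_{\tau_0}$. So $u$ is rigid and has degrees $a\geq0$ over $P_{\tau_0}$ and $\ell\geq0$ over $D$. These degrees are additive at nodes, and $\Sigma\cdot\partial u=a$. The disc $u$ lies in $V$ if $a=0$, and leaves $\overline V$ if $a>0$. The only disc with $(a,\ell)=(1,0)$ is $P_\tau$. We set
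$$w(u)=t_0^a\,T^{\ell[D]}$$
for these discs, with $t_0^2=0$, and $w(u)=0$ for the other non-constant discs. This is a weight $w=w_0+t_0w_1$ over a neighbourhood of $\tau_0$.

The non-constant discs with $w_0\neq0$ lie in $V$, so they are $J$-holomorphic and independent of $\tau$. They form an open and closed set of discs for every structure of ${\cal J}_V$. Hence $w_0$ defines a weight along any path of ${\cal J}_V$. Membership in this set depends only on the underlying simple disc, and distinct simple discs have disjoint boundaries. So $K$ is the disjoint union of two compact sets, $K(w_0)$ and a set $K'$, and $\partial D\subset K(w_0)$.

By $(*)$, the set $K(w)$ avoids $K'$ at time $\tau_0$. Choose an open set $U'\subset U$ which contains $\Sigma$ and $K(w)$ at time $\tau_0$, and whose closure avoids $K'$. Choose generic times $\tau_-<\tau_0<\tau_+$ so close that $K(w)\subset[\tau_-,\tau_+]\times U'$ over this interval. At the times $\tau_\pm$, the discs with $w_1\neq0$ have degree $a=1$, so they are not multiple covers. They are therefore embedded and regular, finite in number, and their boundaries avoid $K$.

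\subsubsection{The relation}

Let $b$ be a solution on $U$ for $J$ and the standard weight, with coordinates $y$. Its restriction to $U'$ is a solution for $w_0$, since the other discs have their boundaries in $K'$. By Lemma \ref{lemmasol}, extend it first along a path of ${\cal J}_V$ from $J$ to $J_{\tau_-}$ and then over $[\tau_-,\tau_+]$. The set $K(w_0)$ does not move, so the holonomy along a cycle $c$ of $U'\setminus K$ remains equal to $\chi(c)$.

Now apply Lemma \ref{lemmaflux}. The discs $P_{\tau_+}$ and $P_{\tau_-}$ have the same sign, so we obtain
$$\chi(\partial P_{\tau_+})-\chi(\partial P_{\tau_-})=\sum_u\pm T^{\ell(u)[D]}\chi(\partial u),$$
where $u$ runs over the discs with $w_1(u)\neq0$ and $\ell(u)\geq1$ at the two times $\tau_\pm$. The cycle $\partial u-\partial P_{\tau_-}$ is homologous to $\ell(u)\partial D$ in $L$. Dividing by $\chi(\partial P_{\tau_-})$ thus gives
$$\chi(\partial P_{\tau_+}-\partial P_{\tau_-})\in1+\B .$$
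By $(*)$, if $\tau_\pm$ are close enough to $\tau_0$, the annulus swept out by $\partial P_\tau$ meets $K$ only near $q_0$. It meets $\partial D$ once, transversally. So $\partial P_{\tau_+}-\partial P_{\tau_-}$ is homologous in $U\setminus K$ to a cycle $m$ of $\Omega\setminus K$ which links $\partial D$ once. This proves (\ref{claim}) and Proposition \ref{propint}. $\square$

\subsection{The ring of holonomies}

A {\it spine} is a finite graph $G\subset L$ which avoids the boundaries of all the rigid discs of area at most $E$ and whose complement $U$ is thin. These boundaries lie in a countable union of curves, so any graph can be moved off them. Any non-empty graph avoiding them can be enlarged to a spine. Indeed, the complement of a regular neighbourhood has a handle decomposition without three-handles, and we add the cocores of the two-handles in general position.

Let $M\subset M'$ be the kernels of the maps from $H_1(U)$ to $H_1(L)$ and to $H_1(X)$. The group $M$ is generated by small meridians of the edges of $G$, and
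$$M'/M=\Gamma=\ker\big(H_1(L)\to H_1(X)\big).$$
By Proposition \ref{propint}, $\chi(c)\in\Lambda[M']$ for every cycle $c$ of $U\setminus K$ which bounds in $X$.

\begin{defi}
The {\em ring of holonomies} of a generic datum is
$$\Q=\Lambda[M']\,\big/\,\big(\chi(m)-1\ ;\ m\text{ a meridian of an edge of }G\big).$$
It satisfies $\Q/\Lambda_+\Q=(\Lambda/\Lambda_+)[\Gamma]$. An {\em equivalence} between two such rings is an isomorphism of $\Lambda$-algebras which induces the identity of this quotient.
\end{defi}

\begin{lemma}\label{lemmaspine}
Two choices of spine and of coordinate loops give equivalent rings, and the equivalence respects the elements $\chi(c)$.
\end{lemma}

\proof
Let $c_i'$ be other coordinate loops of $U$, with associated homomorphism $\chi'$. A solution with coordinates $y$ has new coordinates $y'_i=\chi(c_i')$, so this substitution carries $\chi'$ to $\chi$. By Proposition \ref{propint} it is an automorphism of $\Lambda[H_1(U)]$, equal to the identity modulo $\Lambda_+$. It preserves $\Lambda[M']$, as does its inverse.

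After a small isotopy, two spines are contained in a third one, so it remains to treat the case $G\subset G'$. Let $U'=L\setminus G'$. The map $H_1(U')\to H_1(U)$ is onto, and its kernel is generated by the meridians of the new edges, which bound in $U\setminus K$. As coordinates on $U'$, take coordinate loops of $U$ together with a basis of this kernel made of combinations of these meridians. A solution on $U$ with coordinates $y$ restricts to a solution on $U'$ with coordinates $(y,1)$. Hence $\chi(c)(y)=\chi'(c)(y,1)$. The relations of the new edges amount to setting the new coordinates equal to $1$, and the other relations then become those of $G$. $\square$

\section{Open Gromov-Witten invariants in dimension six}

\subsection{Statement of the results}

We consider two cases.
\begin{itemize}
\item[(I)] At least one incidence condition is a point of $L$. We take for $B_0$ a linking sphere of this point, small enough for Lemma \ref{lemmapoints}, and set $\Psi=0$.
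\item[(II)] The constraints are arbitrary and $L$ bounds an integral four-chain $C$ of $X$, which we fix. We set $\Psi=\pm\sum_v\sgn(v)(v\cdot C)\,T^{\alpha(v)}$, where $v$ runs over the rigid spheres carrying $B_0$. The universal sign is fixed in \S\ref{subsubspheres}.
\end{itemize}
For a generic datum, let
$$\Phi=\sum_u\sgn(u)\,T^{\alpha(u)}\,\chi(\partial u)+\Psi\ \in\Q,$$
where $u$ runs over the rigid discs carrying $B_0$. In both sums the index $0$ is omitted from $T^\alpha$. The sums are finite and involve only embedded regular curves.

\begin{theo}\label{theomain}
Let $L$ be a closed connected Spin Lagrangian submanifold of a closed connected symplectic six-manifold $(X,\omega)$, and let $E>0$. In case (I) as in case (II), the pair $(\Q,\Phi)$ depends up to equivalence neither on the generic tame almost-complex structure nor on the choice of the constraints in their homology classes in $X\setminus L$.
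\end{theo}

\begin{cor}\label{cornumbers}
Assume that $\Gamma$ is finite, of exponent $\nu$. Then there is a unique homomorphism of $\Lambda$-algebras $\rho:\Q\to\Lambda[1/\nu]$ which sends every $y^\lambda$ to $1$ modulo $\Lambda_+$. For $d\in H_2(X,L)$ with $0<\omega(d)\leq E$, the coefficient
$$GW_d(X,L;B_0,\dots,B_s)\in\Z[1/\nu]$$
of $T^dt_1\cdots t_s$ in $\rho(\Phi)$ depends neither on $E$, nor on $J$, nor on the choice of the constraints in their homology classes. It is an integer if $H_1(L;\Z)$ injects into $H_1(X;\Z)$.
\end{cor}

Let $A$ be a non-zero torsion-free ring. By flatness, $H_1(L;A)$ injects into $H_1(X;A)$ if and only if $\Gamma\otimes A=0$, that is, if and only if $\Gamma$ is finite and $\nu$ is invertible in $A$. So Corollary \ref{cornumbers} gives invariants in $A$ under the homological hypothesis of \cite{Wel} alone. They extend those of \cite{Wel}, by the next proposition and the uniqueness of $\rho$.

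\begin{prop}\label{propcompare}
In case (I), assume that $L$ bounds no Maslov zero $J$-holomorphic disc. Let $A$ be any commutative ring such that $H_1(L;A)$ injects into $H_1(X;A)$. Then there is a homomorphism of $\Lambda$-algebras $\rho:\Q\to\Lambda\otimes A$, sending every $y^\lambda$ to $1$ modulo $\Lambda_+$, such that the coefficient of $T^dt_1\cdots t_s$ in $\rho(\Phi)$ is Welschinger's count of discs weighted by their self-linking weights.
\end{prop}

\begin{rem}
Here is an example with $\Gamma$ infinite. Let $L$ be monotone, with $H_1(L)$ torsion-free and $H_1(X)=0$, and take two points of $L$ as constraints. Let $W$ be the potential counting the Maslov two discs through a point. By (\ref{meridian}), $\Q$ is the quotient of $\Lambda[H_1(L)]$ by $t_1$ times the logarithmic derivatives of $W$, and $\Phi=W+t_1W_2$. The count $W_2$ of Maslov four discs through both points thus lies in the Jacobian ring of $W$. Compare \cite{BC}.
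\end{rem}

\subsection{Proof of Theorem \ref{theomain}}

Join two generic data by a generic family. In case (I), we first choose the paths of structures, of points and of other constraints. Passing through a point has codimension four for a sphere, so no sphere of index at most two meets the point of $L$ along the way. Taking $B_0$ small, we may thus assume that no rigid sphere of area at most $E$ carries $B_0$ in the family.

By Lemma \ref{lemmaspine} and the compactness of $[0,1]$, it suffices to show that every time $\tau_0$ has a neighbourhood in which all generic times give the same pair $(\Q,\Phi)$. Let $\tau_-<\tau_+$ be generic times close to $\tau_0$. All curves below have area at most $E$.

\subsubsection{Invariance of the ring}

At time $\tau_0$, the boundaries of the rigid discs form a compact set contained in a countable union of curves. Choose a spine, coordinate loops and meridians which avoid this set. They still avoid the boundaries at nearby times. By Lemma \ref{lemmasol}, a solution at $\tau_-$ extends to a solution $b$ on $[\tau_-,\tau_+]\times U$, whose holonomies along the coordinate loops and the meridians are constant. So the Laurent polynomials $\chi(m)$ are the same at $\tau_-$ and $\tau_+$, and so are the rings $\Q$.

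\subsubsection{Contribution of discs}

Let $Y$ be the union of the images of the rigid discs at time $\tau_0$ which do not carry $B_0$. Let $u_0$ be a rigid disc at time $\tau_0$ which carries $B_0$. By Proposition \ref{propgeneric}, its image contains a unique simple curve $v$ meeting $B_0$, with multiplicity one. Either $v$ is a disc and the rest of the image lies in $Y$, or $v$ is a sphere meeting $L$ and is the whole image. The second case is an accident, so it occurs for at most one $v$.

Choose a small isolating neighbourhood $\O_v$ of $v\cup Y$. By Gromov compactness, a rigid disc in $\O_v$ which carries $B_0$ is close to one made of $v$ and of components in $Y$. If $v$ is a disc, choose a point of $\partial v$ involved in no accident, and a small two-disc $\Sigma_v\subset U\setminus Y$ meeting $\partial v$ positively at this point. For $\O_v$ small and $\tau$ near $\tau_0$, every rigid disc $u$ in $\O_v$ carrying $B_0$ then avoids $\partial\Sigma_v$ and satisfies $\Sigma_v\cdot\partial u=1$.

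By compactness, finitely many sets $\O_1,\dots,\O_n$ of this kind suffice to contain each rigid disc carrying $B_0$ at the times near $\tau_0$. If there is a sphere, we list it first. Let ${\cal Z}_i$ be the set of these discs which lie in $\O_i$ and in no earlier $\O_j$. The ${\cal Z}_i$ form a partition into open and closed sets. All the $\O_j$ contain $Y$, so attaching or removing a rigid disc which does not carry $B_0$ preserves each ${\cal Z}_i$, within the area bound. We therefore obtain a weight by adding to the standard weight the function equal to $t_0T^{\alpha(u)}$ on ${\cal Z}_i$.

When ${\cal Z}_i$ comes from a disc $v$, Lemma \ref{lemmaflux} applies to this weight, to $b$ and to $\Sigma_v$. It shows that
$$\sum_{u\in{\cal Z}_i}\sgn(u)\,T^{\alpha(u)}\chi(\partial u)$$
is the same at $\tau_-$ and $\tau_+$. This concludes the proof in case (I).

\subsubsection{Contribution of spheres}\label{subsubspheres}

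In case (II), Proposition \ref{propgeneric} shows that the rigid spheres carrying $B_0$ are simple, so they form a compact one-manifold over $[0,1]$. Hence $\Psi$ changes only when such a sphere $v$ crosses $L$. The number $v\cdot C$ then jumps by the sign of the crossing.

This is the only accident at that time, so the crossing point is not in $Y$. The discs of ${\cal Z}_1$ are close to $v$ and have their boundaries in a small ball disjoint from $Y$. Thus $\chi(\partial u)=1$ for all of them. By the gluing theorem for a collapsing boundary, they form a half-open interval ending at $v$, and this end is oriented, up to a universal sign, by the product of $\sgn(v)$ and the sign of the crossing. See Proposition 3.8.27 of \cite{FOOO}, and \cite{Fuk11}. We choose the sign in $\Psi$ so that the two jumps cancel. $\square$

\subsection{Numerical invariants}

\subsubsection{Proof of Corollary \ref{cornumbers}}

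We first show that $K$ has a neighbourhood $N$ such that $H_1(N)$ is mapped into $\Gamma$. The boundaries of the rigid discs making up $K$ form a compact countable space for the Hausdorff distance, hence a totally disconnected one. Partition it into finitely many open and closed subsets, each made of circles lying in a tubular neighbourhood of a single boundary. The unions of the circles of these subsets are disjoint compact sets. We take for $N$ a union of disjoint neighbourhoods of them inside these tubes.

Let $m$ be a combination of meridians of $G$ which bounds a chain $\Sigma$ in $U$. Capping $\Sigma$ with meridian discs, which we may assume to avoid $N$, gives a two-cycle $\widehat\Sigma$ of $L$. For a solution $b$,
$$\log\hol_m(b)=\pm\int_{\widehat\Sigma}F(b).$$
The form $F(b)=\pm db$ is closed and compactly supported in $N$. Its class is thus Poincar\'e dual to a class with coefficients in $\Gamma\otimes\R=0$. Hence $\chi(m)=1$.

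So $\chi$, restricted to combinations of meridians, factors through the free abelian group $M$. For a basis $(m_i)$ of $M$, the relations of $\Q$ read
$$y^{m_i}=g_i(y),\qquad g_i\in1+\Lambda_+[M'].$$
The group $1+\Lambda_+[1/\nu]$ is uniquely $\nu$-divisible, by the binomial series, and $\nu M'\subset M$. So a homomorphism from $M'$ to this group is freely determined by its values on the $m_i$. The coefficients of the $g_i$ generate a nilpotent ideal, and the relations therefore have a unique solution, obtained by iteration. This gives the existence and uniqueness of $\rho$.

By uniqueness, $\rho$ is compatible with equivalences, so $\rho(\Phi)$ is invariant by Theorem \ref{theomain}. Lowering $E$ reduces the standard weight, the solutions and $\rho$ modulo the classes of larger area, which gives the independence of $E$. $\square$

\subsubsection{Proof of Proposition \ref{propcompare}}\label{subsubcompare}

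We first check that $\kappa=1$ in (\ref{meridian}). This sign is universal, so one example suffices. Consider two rigid discs $u_1$, $u_2$ with disjoint non-empty sets of constraints, whose boundaries cross so that their linking number increases by one. Halves of real lines of $\C P^3$ provide such a crossing. Apply Lemma \ref{lemmaflux} in an isolating neighbourhood of $u_1\cup u_2$, with $u_1$ carrying $B_0$. By (\ref{meridian}), the signed number of discs obtained by gluing $u_1$ and $u_2$ changes by $-\kappa\sgn(u_1)\sgn(u_2)$. By Proposition 1.9 of \cite{Wel}, it changes by $-\sgn(u_1)\sgn(u_2)$. So $\kappa=1$.

Under our hypotheses, $K$ is a finite link. Each of its components is the boundary of a disc $v$ carrying a constraint, and bounds a chain $\Sigma_v$ of $L$ with coefficients in $A$. Set $lk(u,v)=\partial u\cdot\Sigma_v$. By nilpotency, the equations
$$\xi_u=\sgn(u)\,T^{\alpha(u)}\prod_{v\neq u}\big(1+lk(u,v)\,\xi_v\big)$$
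have a unique solution in $\Lambda\otimes A$, and $\xi_u^2=0$. Hence
$$\psi(c)=\prod_v\big(1+(c\cdot\Sigma_v)\,\xi_v\big)$$
is a character of $H_1(L\setminus K)$. It satisfies the relations (\ref{meridian}).

Define $\rho$ on $\Lambda[H_1(U)]$ by $\rho(y_i)=\psi(c_i)$. The characters $\rho\circ\chi$ and $\psi$ of $H_1(U\setminus K)$ agree on the coordinate loops, and both satisfy (\ref{meridian}). The coordinate loops and the meridians $m_u$ generate this group, so the two characters agree, by induction on the powers of the ideal generated by the $T^{\alpha(v)}$. Since $\psi$ is trivial on the meridians of $G$, the map $\rho$ descends to $\Q$, and
$$\rho(\Phi)=\sum_u\sgn(u)\,T^{\alpha(u)}\prod_v\big(1+lk(u,v)\,\xi_v\big),$$
where $u$ runs over the discs carrying $B_0$.

Now substitute repeatedly for the $\xi_v$. We obtain a sum over trees rooted at $u$, whose vertices are discs with disjoint sets of constraints, because $t_j^2=0$. Each tree appears once, with the product of the signs of its vertices and of the linking numbers of its edges. Collect the trees with a given set of vertices. The sum of the products of linking numbers is then the sum over the spanning trees of the complete graph, which is the self-linking weight of \cite{Wel}. Finally, by Lemma \ref{lemmapoints}, replacing the linking spheres by the points of $L$ changes neither the signs nor these linking numbers. $\square$

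\end{document}
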